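\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\parskip \smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title[Geodesics in non-solvable LPP]{Superdiffusivity and deviation bounds for geodesics in last passage percolation without exact solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

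\begin{abstract}
We study last passage percolation on $\Z^2$ with i.i.d.\ weights on the horizontal edges, assuming only that their density on $[0,1]$ is bounded below. We prove that point-to-line geodesics are superdiffusive in every direction: the endpoint has variance at least $n^{1+\alpha}$ for some $\alpha>0$. No hypothesis on the limit shape is made. We also show that the exponential cost of displacing the endpoint by $tn$ is, up to constant factors, the area of an explicit cap of the dual limit shape, and we give corresponding bounds for the midpoint of a point-to-point geodesic. In a direction of finite nonzero curvature both costs are of order $|t|^3n$, as in the exactly solvable models. In every direction they are $O(|t|^{2+\alpha}n)$, because the derivative of the shape function is H\"older continuous with an exponent larger than $1/2$.
\end{abstract}

\maketitle

\section{Introduction}
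This paper concerns last passage percolation (LPP) on $\Z^2$ with up/right paths, in which the horizontal edges carry i.i.d.\ weights and the vertical edges carry none. Let $\omega(y,j)$ be the weight of the edge from $(y-1,j)$ to $(y,j)$, which we call the edge $(y,j)$. Our only assumption is that
\begin{equation}\label{e:ass}
\text{$\omega$ takes values in $[0,1]$ and has a density there which is at least $1/\kappa$,}
\end{equation}
for some $\kappa<\infty$. Put $\mu=\E\omega$. With Bernoulli weights one gets the exactly solvable model of Sepp\"al\"ainen and Johansson \cite{Sep98,Joh01}. No law satisfying \eqref{e:ass}, including the uniform law, is known to be solvable.

A path through the rows $1,\dots,n$ is a sequence of integers $\gamma_0\le \gamma_1\le\dots\le\gamma_n$; in row $j$ it runs from $(\gamma_{j-1},j)$ to $(\gamma_j,j)$. Its weight $\ell(\gamma)$ is the sum of the weights of its edges. Let $T_n(y)$ be the largest weight of a path with $\gamma_0=0$ and $\gamma_n=y$. The shape function and its dual are
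$$g(v)=\lim_{n\to\infty}\frac{T_n(\lfloor vn\rfloor)}{n},\qquad G(h)=\sup_{v\ge0}\,(g(v)-hv).$$
For a \emph{tilt} $h\in(\mu,1)$, the point-to-line passage time from $x$ is
$$F_n^h(x)=\max_{\gamma:\,\gamma_0=x}W^h(\gamma),\qquad W^h(\gamma)=\ell(\gamma)-h(\gamma_n-\gamma_0).$$
We write $F_n^h=F_n^h(0)$, denote the almost surely unique maximizer by $\Gamma$, and put $X_n^h=\Gamma_n$. The tilt selects the direction of the geodesic. Call $v\in(0,\infty)$ and $h\in(\mu,1)$ \emph{dual} if $G(h)=g(v)-hv$. Every direction has a dual tilt and every tilt has a dual direction.

KPZ universality predicts that geodesics wander on the scale $n^{2/3}$, with tails that decay like the exponential of a cube. For exponential LPP, Agarwal and Basu \cite{AB24} found the exact constants in these cubic tails, for the endpoint and for the midpoint. For lattice models with general weights it has remained open to show that the geodesic in a prescribed direction wanders more than a random walk. Our first theorem proves this for the model above.

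\begin{theorem}\label{t:super}
For every compact set $H\subset(\mu,1)$ there exist $\alpha>0$ and $N_0$ such that for all $h\in H$ and $n\ge N_0$,
$$\Var(X_n^h)\ge n^{1+\alpha}.$$
\end{theorem}

We next turn to the tails. For dual $v$ and $h$, let
$$\cA(t)=\int\big[G(h)+(h-u)(v+t)-G(u)\big]_+\,du .$$
This is the area of the cap cut from the epigraph of $G$ by the line of slope $-(v+t)$ through $(h,G(h))$. Let $X_n^{\rm mid}$ be the position $\gamma_n$ of the geodesic for $T_{2n}(\lfloor 2vn\rfloor)$. For $t>0$ put
$$p_n^{\rm end}(t)=\P\big(X_n^h\ge (v+t)n\big),\qquad p_n^{\rm mid}(t)=\P\big(X_n^{\rm mid}\ge(v+t)n\big),$$
and for $t<0$ reverse the two inequalities.

\begin{theorem}\label{t:dev}
Let $v$ and $h$ be dual. There exist $c,C,t_0>0$ such that for $0<|t|<t_0$, as $n\to\infty$,
\begin{align*}
e^{-Cn\cA(t)-o(n)}&\le p_n^{\rm end}(t)\le e^{-cn\cA(t)+o(n)},\\
e^{-Cn\max\{\cA(t),\cA(-t)\}-o(n)}&\le p_n^{\rm mid}(t)\le e^{-cn\min\{\cA(t),\cA(-t)\}+o(n)}.
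\end{align*}
\end{theorem}

Caps of a parabola have cubic area, which gives the following.

\begin{corollary}\label{c:cubic}
Suppose that $c_1s^2\le g(v)+hs-g(v+s)\le c_2s^2$ for all small $s$, where $c_1,c_2>0$. Then for small $t\neq0$ and large $n$, both $p_n^{\rm end}(t)$ and $p_n^{\rm mid}(t)$ lie between $e^{-C|t|^3n}$ and $e^{-c|t|^3n}$. The lower bound needs only the inequality with $c_2$, and therefore holds for almost every $v$.
\end{corollary}

Theorem \ref{t:super} also controls the shape function in all directions.

\begin{theorem}\label{t:shape}
The function $g$ is differentiable on $(0,\infty)$, and on each compact interval $g'$ is H\"older continuous with an exponent larger than $1/2$. For every $v>0$ there exist $\alpha,C>0$ such that $\cA(t)\le C|t|^{2+\alpha}$ for all small $t$.
\end{theorem}

These results have limits. The exponent $\alpha$ is not explicit, and we do not reach the predicted value $1/3$ in Theorem \ref{t:super}. Theorem \ref{t:dev} concerns displacements of order $n$ and does not identify constants. We also do not treat vertex weights: the absence of vertical weights is what gives the Lipschitz bound \eqref{e:lip} below.

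\subsection{Ideas of the proofs and a discussion of earlier work}
Start two geodesics at distance $x$ and consider the competition interface between them. Deleting one weight next to the interface in each row leaves an i.i.d.\ environment in which the distance is $x-1$. The larger of the two passage times can decrease only if the winning geodesic touches the interface, and changing a single weight turns a touch into an exact tie. So the effect of moving the sources apart is bounded by the density of ties. Inserting a weight gives a bound in the opposite direction. Together these say that the passage time profile is comparable to a random walk. They imply that the exponential moments of $F_n^h$ lie between two averages of $G$ (Proposition \ref{p:mgf}), and Theorem \ref{t:dev} follows by convex duality.

The same comparison shows that $\Var(X_n^h)$ dominates $\sum_x\Cov(F_n^h(0),F_n^h(x))$. This sum is at least of order $n/q$ if the geodesic spends a positive fraction of its time on a set of density $q$ which can be recognized from the rows above. Such a set exists. A typical starting point falls short of the limiting growth rate by an amount comparable to the fluctuations, whereas a point on a long geodesic does not. Points of the geodesic are therefore slightly exceptional on each of about $\log n$ independent scales, which gives $q=n^{-\alpha}$.

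The exponent $2/3$ was first proved in a solvable model by Johansson \cite{Joh00}. For lattice first passage percolation, Licea, Newman and Piza \cite{LNP96} proved lower bounds $1/2$ and $3/5$ for exponents whose definitions allow a choice of direction or use nearly optimal paths. W\"uthrich \cite{Wut98} proved superdiffusivity in a rotationally invariant model, where symmetry provides the curvature. Landim, Quastel, Salmhofer and Yau \cite{LQSY04} did so for the asymmetric exclusion process, using its explicit invariant measures. Neither of these inputs is available here.

Large deviations of geodesics were studied for the directed landscape in \cite{DDV24}, and for general vertex weights in \cite{ABGS25,Aga25}. The last two papers express the rate through the upper tail rate function of the passage time, whose order of magnitude was not known. It is conjectured in \cite{ABGS25} that a displacement costs a geodesic no more than it costs a random walk. Theorems \ref{t:dev} and \ref{t:shape} prove the analogue of this for small displacements in our model. Differentiability of planar limit shapes was recently obtained for first passage percolation with gamma weights \cite{Ope26} and for the corner growth model \cite{JRS26}; Theorem \ref{t:shape} is quantitative and has a different proof.

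Several ingredients have precedents. Pulling two populations apart along their interface goes back to Liggett's coupling for the contact process \cite[Theorem VI.1.9]{Lig85}, which gives monotonicity; here we estimate the gain from both sides. Relations between covariance and coalescence in the directed landscape are the subject of \cite{GQX26,Zha26}. Proposition \ref{p:mgf} takes the place of the exact identity of Rains \cite{Rai00} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS20}. The variance lower bound is a conditional version of the one of Newman and Piza \cite{NP95}. The planting of a path in Section \ref{s:dev} follows \cite{AB24,ABGS25}.

\subsection*{Organisation of the paper}
Section \ref{s:prelim} contains elementary estimates. Section \ref{s:apart} proves the two comparison inequalities and the bounds on exponential moments. Theorems \ref{t:super} and \ref{t:shape} are proved in Section \ref{s:super}, and Theorem \ref{t:dev} and Corollary \ref{c:cubic} in Section \ref{s:dev}.

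\section{Preliminary estimates}\label{s:prelim}
Unless stated otherwise, the positive constants $c,C,\lambda_0,\delta_0$ depend only on the weight distribution and on a compact subset of $(\mu,1)$ containing $h$. We drop the superscript $h$ when it is fixed, and write $W_n^h(y)=T_n(y)-hy$.

By superadditivity, $g$ is concave and $\E T_n(y)\le ng(y/n)$. The maximum defining $T_n(y)$ runs over at most $\binom{y+n}{n}$ paths with $y$ edges each, so a union bound gives $g(v)<v$ for $v>0$ and $g(v)/v\to\mu$ as $v\to\infty$. Always using the better of two consecutive rows shows that $g(v)-\mu v\to\infty$. Hence all supergradients of $g$ on $(0,\infty)$ lie in $(\mu,1)$, and $G$ is finite, convex and locally Lipschitz on $(\mu,\infty)$.

\begin{lemma}\label{l:basic}
For $0<\lambda\le\lambda_0$ the limit $\Lambda(\lambda,h)=\lim_n n^{-1}\log\E e^{\lambda F_n^h}$ exists and is convex in $h$. Moreover:
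\begin{enumerate}
\item[(i)] $0<\E F_n\le nG(h)$, $\E F_n/n\to G(h)$, $\E e^{\lambda F_n}\le e^{n\Lambda(\lambda,h)}$, and $0\le\Lambda(\lambda,h)-\lambda G(h)\le C\lambda^2$.
\item[(ii)] For each $K$ there is $C_1=C_1(K,\lambda)$ with $\sum_{y>C_1n}\E e^{\lambda W_n(y)}\le e^{-Kn}$. Both $\max_y\E e^{\lambda W_n(y)}$ and $\sum_y\E e^{\lambda W_n(y)}$ equal $e^{n\Lambda(\lambda,h)+o(n)}$.
\item[(iii)] $\E X_n\le Cn$ and $\P(X_n>Cn)\le e^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path uses at most one edge in each column, so resampling a column changes $T_n(y)$ by at most $1$. The bounded differences inequality gives, for every $h'>\mu$,
$$\E e^{\lambda W_n^h(y)}\le\exp\big(\lambda nG(h')-\lambda(h-h'-\lambda/8)y\big).$$
A fixed $h'\in(\mu,h)$ gives the first claim of (ii). It also gives (iii), since $X_n=y$ implies $W_n(y)\ge0$. Restarting from $X_m$ shows that $F_{m+n}$ dominates the sum of $F_m$ and an independent copy of $F_n$. So $\E F_n$ and $\log \E e^{\lambda F_n}$ are superadditive, $\Lambda$ exists, and the rest of (ii) follows. Taking $h'=h-\lambda/8$ gives $\Lambda(\lambda,h)\le\lambda G(h-\lambda/8)$. Together with $F_n\ge W_n(\lfloor vn\rfloor)$ and Jensen's inequality this proves (i). Convexity follows from H\"older's inequality.
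\end{proof}

\begin{lemma}\label{l:ltail}
For $v,\epsilon>0$ we have $n^{-1}\log\P\big(T_n(\lfloor vn\rfloor)\le n(g(v)-\epsilon)\big)\to-\infty$.
\end{lemma}

\begin{proof}
Choose positive integers $p,q$ with $p/q<v$ and $\E T_q(p)/q>g(v)-\epsilon/2$, and fix $k$. For $0\le i<k$, concatenate the geodesics across the rectangles of edges $((i+l)p,(i+l+1)p]\times(lq,(l+1)q]$, $0\le l<\lfloor n/q\rfloor$. For large $n$ the weights of these $k$ chains are independent lower bounds for $T_n(\lfloor vn\rfloor)$. By Hoeffding's inequality each is at most $n(g(v)-\epsilon)$ with probability at most $e^{-c'n}$, where $c'>0$ does not depend on $k$.
\end{proof}

We use the BK inequality \cite{BK85} in the following form. For two families of paths $\Pi_1,\Pi_2$ and $\lambda>0$,
\begin{equation}\label{e:bk}
\E\max_{\substack{\gamma\in\Pi_1,\ \gamma'\in\Pi_2\\ \text{edge-disjoint}}}e^{\lambda W(\gamma)+\lambda W(\gamma')}\le \E\max_{\gamma\in\Pi_1}e^{\lambda W(\gamma)}\ \E\max_{\gamma'\in\Pi_2}e^{\lambda W(\gamma')}.
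\end{equation}

\section{Moving the sources apart}\label{s:apart}
Fix $h$ and $n\ge1$. Given initial values $f_0^L,f_0^R:\Z\to[-\infty,\infty)$, the value of $\gamma$ as a \emph{left path} is $f_0^L(\gamma_0)+W(\gamma)$, and its value as a \emph{right path} is $f_0^R(\gamma_0)+W(\gamma)$. Let $f_j^L(y)$ and $f_j^R(y)$ be the best such values among paths through rows $1,\dots,j$ ending at $y$. Call the vertex $(y,j)$ \emph{red} if $f_j^R(y)>f_j^L(y)$, and let $Z_j$ be the position of the leftmost red vertex in row $j$, or $+\infty$ if there is none.

Suppose that $Z_0$ is finite and that $(y,0)$ is red whenever $y\ge Z_0$ and $f_0^L(y)>-\infty$. The best right path to a red vertex has only red vertices, so $Z_j\ge Z_{j-1}$. We record three consequences of the definitions.
\begin{enumerate}
\item[(I1)] A left path starting at a non-red vertex stays strictly to the left of the positions $Z_j$ until its first red vertex, which is of the form $(Z_j,j)$.
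\item[(I2)] On an optimal left path, every vertex after a red vertex is red.
\item[(I3)] The event $\{Z_j\le y\}$ depends only on the rows below $j$ and on the edges $(y',j)$ with $y'\le y$. Suppose that in each row with $Z_j<\infty$ we delete the weight at position $Z_j+1$, or that in each such row we insert a fresh weight there, shifting the later weights accordingly. Then the new environment is again i.i.d.
\end{enumerate}

Below, $\Phi(x)=e^{\lambda x}$ if $0<\lambda\le\lambda_0$, and $\Phi(x)=x$ if $\lambda=0$. We shall twice use the identity
\begin{equation}\label{e:min}
\int\Big(e^{\lambda a}+e^{\lambda(b+s)}-e^{\lambda(a\vee(b+s))}\Big)e^{-\lambda s/2}\,ds=\frac4\lambda e^{\lambda(a+b)/2}.
\end{equation}

\subsection{Upper bound}
Take two finite nonempty families of sources $(x_i,a_i)_{i\in L}$ and $(x_i,a_i)_{i\in R}$, with every left position smaller than every right position. Put
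$$M^L=\max_{i\in L}(a_i+F_n(x_i)),\quad M^R=\max_{i\in R}(a_i+F_n(x_i)),\quad V(s)=\E\Phi\big(M^L\vee(M^R+s)\big).$$
Define $\widetilde V(s)$ in the same way after moving all right sources one step to the left. Let $\cM$ be the event that a path attaining $M^L$ and a path attaining $M^R$ share a vertex.

\begin{proposition}\label{p:upper}
For every Borel function $\chi\ge0$,
$$\int\chi(s)\big(V(s)-\widetilde V(s)\big)_+\,ds\le\kappa\,\E\big[\Phi'(M^L)\chi(M^L-M^R);\cM\big].$$
\end{proposition}

\begin{proof}
Define the finite measure $\nu(B)=\E[\Phi'(M^L);M^L-M^R\in B,\cM]$. By Lebesgue's differentiation theorem it suffices to show, for each $s$, that
\begin{equation}\label{e:goal}
V(s)-\widetilde V(s)\le\kappa\liminf_{\epsilon\downarrow0}\epsilon^{-1}\nu((s-\epsilon,s)).
\end{equation}
Write $M=M^L\vee(M^R+s)$ and set
$$f_0^L(y)=\max_{i\in L,\ x_i\ge y}\big(a_i-(1-h)(x_i-y)\big),\qquad f_0^R(y)=s+\max_{i\in R,\ x_i\ge y}\big(a_i-(1-h)(x_i-y)\big).$$
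Removing the first edge of a path shows that $F_n(x-1)<F_n(x)+1-h$ almost surely. So the additional starting points are never optimal, and $M^L$, $M^R$ and $\cM$ are unchanged. Up to the first right source $f_0^R-f_0^L$ is nondecreasing, and from there on $f^L_0=-\infty$. If $Z_0=-\infty$, then $M=M^R+s$ and $V(s)\le\widetilde V(s)$ by translation invariance. Otherwise (I1)--(I3) apply. The function $f=f^L\vee f^R$ satisfies
\begin{equation}\label{e:lip}
f_j(y)-f_j(y-1)\le1-h .
\end{equation}
Indeed, a path to $(y,j)$ either starts in column $y$, in which case we start it in column $y-1$, or it has an edge into column $y$, in which case we omit that edge.

\emph{Step 1: deleting weights.} Delete the weights at the positions $(Z_j+1,j)$. Let $\widetilde M$ be the maximum in the new environment with the right sources moved left by one. By (I3), $\E\Phi(\widetilde M)=\widetilde V(s)$. If $M^L\ge M^R+s$, an optimal left path has no red vertex, so by (I1) its weight is unchanged. If $M^L<M^R+s$, an optimal right path has only red vertices. Its translate one step to the left then collects the same weights as before, except in those rows where it used the deleted edge. Hence
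$$M-\widetilde M\le\sum_{z,j}\mathbf 1_{\cV_{z,j}},$$
where $\cV_{z,j}$ is the event that $M^L<M^R+s$, that $Z_j=z$, and that a path attaining $M$ visits $(z,j)$. By convexity,
\begin{equation}\label{e:touch}
V(s)-\widetilde V(s)\le\sum_{z,j}\E[\Phi'(M);\cV_{z,j}].
\end{equation}

\emph{Step 2: turning a touch into a tie.} Fix the edge $e=(z,j)$ and put $w=f_{j-1}(z)-f_j(z-1)+h$, which does not depend on $\omega_e$. On $\cV_{z,j}$ the vertex $(z,j)$ is red and $(z-1,j)$ is not. So no optimal path to $(z,j)$ uses $e$, which means that $\omega_e<w$, and $w\le1$ by \eqref{e:lip}. Varying $\omega_e$ in $[0,w)$ changes neither $f$ nor the set of optimal paths to any vertex. Thus, given the other weights, $\cV_{z,j}$ is either empty or equal to $\{\omega_e<w\}$, and $M$ is constant on it.

Let $\cV_{z,j}^\epsilon\subset\cV_{z,j}$ be the event that, in addition, $0\le w-\epsilon<\omega_e$ and every left path avoiding $e$ has value at most $M-\epsilon$. Since $M^L<M$ on $\cV_{z,j}$, assumption \eqref{e:ass} and Fatou's lemma give
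\begin{equation}\label{e:tie}
\liminf_{\epsilon\downarrow0}\epsilon^{-1}\E[\Phi'(M);\cV_{z,j}^\epsilon]\ge\kappa^{-1}\E[\Phi'(M);\cV_{z,j}].
\end{equation}
Call $w-\omega_e>0$ the slack of $e$; a path using $e$ loses this amount relative to $f$. On $\cV^\epsilon_{z,j}$, take the best left path to $(z-1,j)$, cross $e$, and continue along the path attaining $M$. This left path is optimal, and its value is $M$ minus the slack. So $\cM$ holds and $M^L-M^R\in(s-\epsilon,s)$.

The events $\cV_{z,j}^\epsilon$ are pairwise disjoint. If two of them held, an optimal left path would use both edges and lose the sum of the two slacks, whereas $M-M^L$ equals each of them. Since $\Phi'(M)\le e^{\lambda\epsilon}\Phi'(M^L)$ on these events, summing \eqref{e:tie} and using \eqref{e:touch} proves \eqref{e:goal}.
\end{proof}

Let $B$ be a two-sided random walk, independent of the weights, with $B(0)=0$ and step density $k(s)=(2\sqrt\kappa)^{-1}e^{-|s|/\sqrt\kappa}$. The exponential martingale gives
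\begin{equation}\label{e:walk}
\P\Big(\max_x(B(x)-\beta|x|)\ge r\Big)\le2e^{-c\beta r}\qquad(0<\beta\le1).
\end{equation}

\begin{corollary}\label{c:upper}
The following hold for all $n\ge1$.
\begin{enumerate}
\item[(i)] For any $\phi:\Z\to[-\infty,\infty)$, we have $\E\sup_x(\phi(x)+F_n(x))\le\E F_n+\E\sup_x(\phi(x)+B(x))$.
\item[(ii)] For $0<\beta\le1$, the variable $\zeta=\sup_x(F_n(x)-F_n(0)-\beta|x|)$ satisfies $\E e^{c\beta\zeta}\le C$.
\item[(iii)] $\Var (F_n)\le C\,\E|X_n-\E X_n|$ and $\sum_{x\in\Z}\Cov(F_n(0),F_n(x))\le C\Var(X_n)$.
\item[(iv)] $\E e^{\lambda(F_n(0)+F_n(x))/2}\ge e^{-\kappa\lambda^2x/4}\,\E e^{\lambda F_n}$ for $x\ge0$ and $0<\lambda\le\lambda_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Take $\lambda=0$ and $\chi=k$. In the sense of distributions, $V''$ is the law of $M^L-M^R$ and $k-\kappa k''$ is the unit mass at $0$. So Proposition \ref{p:upper} gives $\int k(V-\widetilde V)\le\int kV-V(0)$, that is, $V(0)\le\int k\widetilde V$. In words, we may shorten a gap by one unit if we add an independent step of $B$ to all sources on its right. For finitely many sources, repeat this until all of them are at one site. The general case follows by monotone convergence.

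(ii) Apply (i) with $\phi(0)=r\ge0$ and $\phi(x)=-\beta|x|$ for $x\ne0$. By \eqref{e:walk}, $\E(\zeta-r)_+\le C\beta^{-1}e^{-c\beta r}$.

(iii) Write $K(x)=\Cov(F_n(0),F_n(x))$. It is nonnegative by the Harris inequality. It tends to $0$ because $F_n(0)$ is approximated in $L^2$ by the maximum over paths ending at or before $x$, which is independent of $F_n(x)$. Use one source at $0$ and one at $x\ge1$, with $\lambda=0$ and $\chi=1$. Then $\int(V-\widetilde V)$ is half the difference of the variances of $F_n(0)-F_n(x)$ and $F_n(0)-F_n(x-1)$. Two geodesics which meet have the same endpoint, so
$$K(x-1)-K(x)\le\kappa\P(\cM)\le2\kappa\P(|X_n-\E X_n|\ge x/2).$$
Summing over $x\ge1$ gives the first bound. Multiplying by $x$ and summing gives the second.

(iv) Let $H(x)$ be the left side. Use the same two sources with $\chi(s)=e^{-\lambda s/2}$. By \eqref{e:min}, $\frac4\lambda(H(x-1)-H(x))\le\kappa\lambda H(x)$.
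\end{proof}

\subsection{Lower bound}
For the opposite inequality we put a random reward on the last row, so that geodesics which never meet also contribute. Let $S$ be a random walk on $\Z_{\ge0}$ with $S(0)=0$, independent of the weights. Its steps are $\pm1-\lambda^{-1}\log\cosh\lambda$ with equal probabilities, or $\pm1$ if $\lambda=0$. For $x\ge0$ put
$$\widehat F_n(x)=\max_{\gamma_0=x}\big(W(\gamma)+S(\gamma_n)\big),\qquad D_x=\widehat F_n(0)-\widehat F_n(x).$$
A step $\xi$ satisfies $\E\Phi(a+\xi)=\Phi(a)$, so $\E\Phi(\widehat F_n(x))$ does not depend on $x$.

\begin{proposition}\label{p:lower}
Let $V_x(s)=\E\Phi(\widehat F_n(0)\vee(\widehat F_n(x)+s))$ and $b=(1-h)/3$. For $x\ge1$ and all $s$,
$$V_{x+1}(s)-V_x(s)\ge c\,\E\big[\Phi'(\widehat F_n(x)+s);\ s-b<D_x<s\big].$$
\end{proposition}

\begin{proof}
Take $f_0^L(0)=0$ and $f_0^R(x)=s$, all other initial values being $-\infty$. Insert fresh weights $\omega_j^*$ at the positions $(Z_j+1,j)$, and a fresh step $\xi^*$ in $S$ at position $Z_n+1$. Let $M$ be the maximum in the old system and $M^*$ the maximum in the new one, with the right source at $x+1$. By (I3), $\E\Phi(M^*)=V_{x+1}(s)$. We condition on the old system.

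If $D_x\ge s$, the optimal left path has no red vertex and $M^*\ge M$. Suppose that $r=s-D_x>0$. The optimal right path is red, so its translate one step to the right has value $M+\xi^*$. If the optimal left path has no red vertex, it keeps its value $M-r$. Otherwise, by (I1) and (I2), it enters the red region at some $(Z_j,j)$ and stays there. It can then take the inserted edge and continue translated, for a value of $M-r+\omega_j^*-h+\xi^*$. In the two cases, respectively,
$$M^*\ge M+\xi^*+(-r-\xi^*)_+,\qquad M^*\ge M+\xi^*+(\omega_j^*-h-r)_+ .$$
The conditional mean of $\Phi(M+\xi^*)$ is $\Phi(M)$. When $r<b$, the last term in each bound exceeds $b$ with conditional probability at least $c$. Since $|\xi^*|\le2$, the proposition follows.
\end{proof}

\begin{corollary}\label{c:lower}
The following hold for all $n\ge1$.
\begin{enumerate}
\item[(i)] If $0<\lambda\le\lambda_0$, then $\E e^{\lambda(\widehat F_n(0)+\widehat F_n(x))/2}\le e^{-c\lambda^2(x-1)}\,\E e^{\lambda\widehat F_n(0)}$ for $x\ge0$.
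\item[(ii)] Let $\lambda=0$. For each $K>0$ there are $c_K>0$ and $x_K$ such that $\E(\pm D_x-K\sqrt x)_+\ge c_K\sqrt x$ for $x\ge x_K$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $H(x)$ be the left side. Integrating Proposition \ref{p:lower} against $e^{-\lambda s/2}$ and using \eqref{e:min} gives $\frac4\lambda(H(x)-H(x+1))\ge c\lambda H(x)$ for $x\ge1$. Also $H(1)\le H(0)$ by Cauchy--Schwarz.

(ii) All the $D_i$ are centered. Integrating Proposition \ref{p:lower} against $\psi''$ gives, for smooth convex Lipschitz $\psi$ and $i\ge1$,
\begin{equation}\label{e:cvx}
\E\psi(D_{i+1})-\E\psi(D_i)\ge c\,\E\min_{|z-D_i|\le1}\psi''(z).
\end{equation}
In particular the $D_i$ increase in convex order. Let $\theta=A/\sqrt x\le1$, where $A$ is chosen below, and put
$$\phi(w)=\log(1+e^w),\quad w_i=\theta(\pm D_i-K\sqrt x)-1,\quad a_i=\E\phi(w_i),\quad U=\E(w_x+1)_+ .$$
We have $|(\log\phi'')'|\le1$ and $\phi(w)-(w+1)_+\le4\phi''(w)\le1$. Since $\E(w_i+1)_+\le U$ for $i\le x$, \eqref{e:cvx} gives $a_{i+1}-U\ge(1+c\theta^2)(a_i-U)$. Further, $a_x-U\le1$, and $a_1\ge\phi(-AK-1)$ by Jensen's inequality. Hence $U\ge\frac12e^{-AK-1}-e^{-cA^2}$. This is positive for a large $A=A(K)$, and $U=\theta\,\E(\pm D_x-K\sqrt x)_+$.
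\end{proof}

\subsection{Exponential moments}
\begin{proposition}\label{p:mgf}
There exists $a>0$ such that for $0<\lambda\le\lambda_0$,
$$\frac1{4a}\int_{h-2a\lambda}^{h+2a\lambda}G(u)\,du\le\Lambda(\lambda,h)\le\frac1{4\kappa}\int_{h-2\kappa\lambda}^{h+2\kappa\lambda}G(u)\,du .$$
\end{proposition}

\begin{proof}
Put $\Lambda_\beta=\Lambda(\lambda/2,h-\beta\lambda)+\Lambda(\lambda/2,h+\beta\lambda)$ and $\Lambda=\Lambda(\lambda,h)$. We show that
\begin{equation}\label{e:split}
\Lambda_a\le\Lambda\le\Lambda_\kappa .
\end{equation}
The proposition follows by iterating \eqref{e:split}: the sum $\sum_{i\ge0}\pm2^{-i}$ with independent fair signs is uniform on $[-2,2]$, and $\Lambda(\lambda,\cdot)/\lambda\to G$ locally uniformly as $\lambda\to0$. Write $P_j(z)=\E e^{\lambda W_j^h(z)/2}$.

For the lower bound, let $z\ge z'\geq 0$ and consider paths from $0$ and from $x=z-z'$ which both end at $z$. The Harris inequality, the identity $\E e^{\lambda S(y)}=1$ and Corollary \ref{c:lower}(i) give
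$$P_n(z)P_n(z')\le e^{-c\lambda^2(|z-z'|-1)}\sum_y\E e^{\lambda W_n(y)} .$$
By symmetry this holds for all $z,z'\ge0$. Multiply by $e^{c\lambda^2(z-z')}$ and maximize over $z$ and $z'$. Lemma \ref{l:basic}(ii) gives $\Lambda_{2c}\le\Lambda$.

For the upper bound, suppose that $\Lambda_\kappa<\Lambda$. The geodesics from $0$ and $x$ are either disjoint, or have a first common vertex $(z,j)$ and agree after it. The edges available after $(z,j)$ are different from those available before it. So \eqref{e:bk} gives
$$\E e^{\lambda(F_n(0)+F_n(x))/2}\le e^{n\Lambda_0}+\sum_{j=1}^n\sum_{z\ge x}P_j(z)P_j(z-x)e^{(n-j+1)\Lambda}.$$
By convexity $0<\Lambda_0\le\Lambda_\kappa$. Changing the tilt to $h-\kappa\lambda$ in $P_j(z)$ and to $h+\kappa\lambda$ in $P_j(z-x)$ gives
$$P_j(z)P_j(z-x)\le e^{j\Lambda_\kappa-\kappa\lambda^2x/2}.$$
Since $P_j\le P_n$, the terms with $z>C_1n$ contribute at most $1$ if $C_1$ is large. Corollary \ref{c:upper}(iv) now yields
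$$e^{n\Lambda-\kappa\lambda^2x/4-o(n)}\le2e^{n\Lambda_\kappa}+e^{n\Lambda-\kappa\lambda^2x/2+o(n)} .$$
This fails for $x=\lfloor\epsilon n\rfloor$ when $\epsilon>0$ is small and $n$ is large.
\end{proof}

\section{Superdiffusivity of point-to-line geodesics}\label{s:super}
Let $\cG_j$ be the $\sigma$-field generated by the rows above row $j$. By a \emph{test} we mean a family of events $\cE(y,j)$, $y\in\Z$, $1\le j\le n$, such that $\cE(0,j)\in\cG_j$ and $\cE(y,j)$ is its horizontal translate by $y$. Its \emph{density} is $\max_j\P(\cE(0,j))$ and its \emph{success rate} is $n^{-1}\sum_j\P(\cE(\Gamma_j,j))$. Theorem \ref{t:super} is immediate from the next two propositions.

\begin{proposition}\label{p:test}
For each $\epsilon>0$ there are $c_\epsilon>0$ and $N_\epsilon$ with the following property. If $n\ge N_\epsilon$ and some test has density at most $q$ and success rate at least $\epsilon$, then $\Var(X_n)\ge c_\epsilon n/q$.
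\end{proposition}

\begin{proposition}\label{p:sparse}
There are $\alpha,\epsilon>0$ such that, for all large $n$, some test has density at most $n^{-\alpha}$ and success rate at least $\epsilon$.
\end{proposition}

\subsection{Upper bounds on fluctuations}
Put
$$d_m(h)=mG(h)-\E F_m^h\ge0,\qquad\Delta_h(\delta)=G(h+\delta)+G(h-\delta)-2G(h).$$

\begin{lemma}\label{l:deficit}
For $m\ge1$ and $0<\delta\le\delta_0$, we have $d_m(h-\delta)+d_m(h+\delta)\le m\Delta_h(\delta)+C/\delta$. In particular $d_m(h)\le C\sqrt m$.
\end{lemma}

\begin{proof}
Conditioning on the first $m$ rows, Corollary \ref{c:upper}(i) gives $\E F_{m+n}-\E F_n\le\E\max_y(W_m^h(y)+B(y))$ for all $n$. Averaging over $n$ shows that $mG(h)$ obeys the same bound. Let $y_0$ be an integer nearest to $(F_m^{h-\delta}-F_m^{h+\delta})/(2\delta)$. Then for every $y$,
$$W_m^h(y)+\delta|y-y_0|\le\tfrac12(F_m^{h-\delta}+F_m^{h+\delta})+\delta .$$
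As $y_0$ is independent of $B$, \eqref{e:walk} gives $\E\max_y(B(y)-\delta|y-y_0|)\le C/\delta$. This proves the first claim. For the second, apply the first at $h+\delta$ with $\delta=\delta_0m^{-1/2}$, and use that $G$ is locally Lipschitz.
\end{proof}

For the rest of the section fix $h$ and a dual $v$, and write $\Delta=\Delta_h$. The function
$$G_0(u)=G(h+u)-G(h)+uv$$
is convex and nonnegative, and $\Delta(\delta)=G_0(\delta)+G_0(-\delta)$. For a path through $m$ consecutive rows, let $\overline W=W^h-mG(h)$, and let $\overline X$ be its horizontal displacement minus $vm$. Put
$$\overline F_m^u(x)=\max_{\gamma_0=x}\big(\overline W(\gamma)-u\overline X(\gamma)\big)=F_m^{h+u}(x)-mG(h+u)+mG_0(u),\qquad\overline F_m^u=\overline F_m^u(0).$$

\begin{lemma}\label{l:scale}
Suppose that $\delta\le\delta_0$ and $m\Delta(3\delta)\le K/\delta$. Then $\E\exp(\delta\overline F_m^u/(2\kappa))\le C_K$ for $|u|\le2\delta$. For $|u|\le\delta$,
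$$\E(\overline F_m^u)^2\le C_K\delta^{-2},\qquad\E(X_m^{h+u}-vm)^2\le C_K\delta^{-4}.$$
\end{lemma}

\begin{proof}
With $\lambda=\delta/(2\kappa)$, Lemma \ref{l:basic}(i) and Proposition \ref{p:mgf} give $\log\E e^{\lambda\overline F_m^u}\le\lambda m\Delta(3\delta)$. This is the first claim. Now let $|u|\le\delta$. Lemma \ref{l:deficit} at $h+u+\delta$ gives $\E\overline F_m^u\ge-d_m(h+u)\ge-C_K/\delta$. Evaluating the neighbouring tilts on the geodesic for $h+u$ gives
\begin{equation}\label{e:tilt}
\delta|X_m^{h+u}-vm|\le\max_\pm\overline F_m^{u\pm\delta}-\overline F_m^u .
\end{equation}
So $\E|X_m^{h+u}-vm|\le C_K\delta^{-2}$, and Corollary \ref{c:upper}(iii) yields $\Var(\overline F_m^u)\le C_K\delta^{-2}$. This proves the bound on $\E(\overline F_m^u)^2$. Squaring \eqref{e:tilt} proves the last bound.
\end{proof}

\subsection{From a sparse test to a large variance}
Call an edge \emph{light} if its weight is at most $1-\eta$. Call row $j$ \emph{good} for a path $\gamma$ if $\gamma$ uses a light edge in $(\gamma_j-R,\gamma_j]\times(j-R,j]$.

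\begin{lemma}\label{l:good}
For each $\epsilon>0$ there are $\eta\in(0,1)$ and an integer $R$ such that, for large $n$, the expected number of rows that are not good for $\Gamma$ is at most $\epsilon n$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:basic}(iii), Corollary \ref{c:upper}(iii) and Lemma \ref{l:deficit}, with probability tending to one we have $X_n\le Cn$ and $F_n\ge nG(h)-n^{2/3}$. We work on this event. Fix $\epsilon'>0$ and divide the rows into blocks of $r$ rows.

There are $\exp(O(nr^{-1}\log r))$ ways to choose the positions of $\Gamma$ between blocks and the set of blocks in which it has no edge. Fix a choice in which these empty blocks cover at least $\epsilon'n$ rows. If it occurs, $F_n$ is at most a sum of independent point-to-line passage times across at most $(1-\epsilon')n$ rows in total. Since $G(h)>0$, Lemma \ref{l:basic}(i) shows that this sum exceeds $nG(h)-n^{2/3}$ with probability at most $e^{-c'n}$, where $c'>0$ depends on $\epsilon'$ but not on $r$. So for a large $r$, the empty blocks cover at most $\epsilon'n$ rows with probability tending to one.

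For a large $r'$, the blocks in which $\Gamma$ has more than $r'$ edges cover at most $\epsilon'n$ rows. Finally, the probability that some path from $0$ with at most $Cn$ edges has $\epsilon'n/r$ edges which are not light is at most $e^{C'n}\P(\omega>1-\eta)^{\epsilon'n/r}$. This tends to zero if $\eta$ is small.

Take $R=2\max(r,r')+1$. A row is good if its own block and the preceding block each contain between $1$ and $r'$ edges of $\Gamma$, all of them light. Choosing $\epsilon'=\epsilon/10$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:test}]
Apply Lemma \ref{l:good} with $\epsilon/2$. Let $N_e$ be the number of $x\in\Z$ whose geodesic uses the edge $e$ if $e$ is light, and let $N_e=0$ otherwise. Put $\rho_j=\E\big[\E(N_{(0,j)}\mid\cG_j)^2\big]$. We claim that
\begin{equation}\label{e:gk}
\Var(X_n)\ge c_\eta\sum_{j=1}^n\rho_j .
\end{equation}

Let $\psi_e$ be the indicator of $\{\omega_e>1-\eta\}$, normalized to have mean $0$ and variance $1$. Given the other weights, $F_n(x)$ is a constant plus $(\omega_e-\tau)_+$ for some threshold $\tau$, and the geodesic uses $e$ when $\omega_e>\tau$. So the conditional mean of $F_n(x)\psi_e$ is nonnegative, and it is at least $c_\eta$ when $\tau\le1-\eta$. For $e$ in row $j$ it follows that
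$$\E(F_n(x)\psi_e\mid\cG_j)\ge c_\eta\,\P(\text{$e$ is light and lies on the geodesic from $x$}\mid\cG_j).$$
The subspaces $\psi_eL^2(\cG_j)$, where $j$ is the row of $e$, are mutually orthogonal. Bessel's inequality for $H=\sum_{x=1}^lF_n(x)$ gives
$$\Var (H)\ge\sum_{e=(y,j)}\E\big[\E(H\psi_e\mid\cG_j)^2\big].$$
For each edge $(y,j)$ with $l_0\le y\le l$, keep only the starting points in $(y-l_0,y]$. Divide by $l$, and let first $l$ and then $l_0$ tend to infinity. By translation invariance and monotone convergence, $\liminf_l\Var(H)/l\ge c_\eta^2\sum_j\rho_j$. On the other hand, $\Var(H)/l\le C\Var(X_n)$ by Corollary \ref{c:upper}(iii). This proves \eqref{e:gk}.

By translation invariance, the probability that $\cE(\Gamma_j,j)$ holds and $j$ is good equals the expectation, on $\cE(0,j)$, of the number of $x$ whose geodesic $\gamma$ has $\gamma_j=0$ and has $j$ as a good row. It is therefore at most
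$$\sum_{e\in(-R,0]\times(j-R,j]}\E[N_e;\cE(0,j)]\le R\sqrt q\sum_{j-R<i\le j}\sqrt{\rho_i},$$
where $\rho_i=0$ for $i\le0$, and we used that $\cE(0,j)\in\cG_i$ for $i\le j$. Summing over $j$ gives $\epsilon n/2\le R^2(qn\sum_j\rho_j)^{1/2}$. Together with \eqref{e:gk} this is the claim.
\end{proof}

The test which always succeeds already gives $\Var(X_n)\ge cn$ for large $n$. By Lemma \ref{l:scale}, the inequality $n\Delta(3\delta)\le1/\delta$ must then fail when $n$ is a large multiple of $\delta^{-4}$. Hence
\begin{equation}\label{e:cube}
\Delta(\delta)\ge c\delta^3\qquad(0<\delta\le\delta_0).
\end{equation}

\subsection{Construction of the test}
Call $\delta$ \emph{regular} if $\Delta(3\delta)\le1000\Delta(\delta)$. At a regular scale, the mean passage time falls short of its linear approximation by an amount comparable to its fluctuations.

\begin{lemma}\label{l:gap}
There exist $A,c_*>0$ such that for every regular $\delta\le\delta_0$, the integer $m(\delta)=\lceil A/(\delta\Delta(\delta))\rceil$ satisfies $d_{m(\delta)}(h)\ge c_*/\delta$.
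\end{lemma}

\begin{proof}
Write $m=m(\delta)$. Lemma \ref{l:scale} applies with $K=2000A$. On $[-2\delta,2\delta]$ the function $G_0$ has Lipschitz constant at most $\Delta(3\delta)/\delta$. So Lemma \ref{l:deficit} with radius $\epsilon\delta$, $\epsilon\le1/2$, gives
$$d_m(h\pm\delta)\le2000\,\epsilon\, m\Delta(\delta)+C/(\epsilon\delta).$$
Choose $\epsilon$ small and then $A\ge2$ large, so that the right side is at most $m\Delta(\delta)/4$. We have $X_m^{h+\delta}\le X_m^h\le X_m^{h-\delta}$, and $r=X_m^{h-\delta}-X_m^{h+\delta}$ satisfies
$$\delta\,\E r\ge\E\big[\overline F_m^{\delta}+\overline F_m^{-\delta}-2\overline F_m^0\big]\ge m\Delta(\delta)/2\ge1/\delta .$$
Also $\E r^2\le C\delta^{-4}$ by Lemma \ref{l:scale}. By the Paley--Zygmund and Markov inequalities, with probability at least $c$ one of the points $X_m^{h\pm\delta}$, call it $y$, is at a distance $x\in[\delta^{-2}/4,C\delta^{-2}]$ from $X_m^h$. Since $y$ is optimal for its own tilt,
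$$W_m^h(y)\ge F_m^h-\delta x\ge F_m^h-C\sqrt x .$$

Now condition on the first $m$ rows, take $\lambda=0$, and bound $\widehat F_{m+n}(0)$ below by the better of the continuations from $X_m^h$ and from $y$. Corollary \ref{c:lower}(ii) gives
$$\E\widehat F_{m+n}(0)-\E\widehat F_n(0)\ge\E F_m^h+c/\delta\qquad(n\ge1).$$
For every small $\beta>0$ we have $\widehat F_n(0)\le F_n^{h-\beta}+\max_z(S(z)-\beta z)$, so $\limsup_n\E\widehat F_n(0)/n\le G(h)$. Therefore $mG(h)\ge\E F_m^h+c/\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sparse}]
We choose a small constant $\epsilon_0$, a large constant $L$ and a large constant $Q$, in this order, and then decrease $\delta_0$ if necessary.

\emph{Step 1: scales.} The ratios $\Delta(3^{-i+1})/\Delta(3^{-i})$ are at least $1$, and by \eqref{e:cube} their product over $i_0\le i\le J$ is at most $C\,27^J$. So at least $J/2-C$ of these scales $3^{-i}$ are regular. We can therefore choose regular scales
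$$\delta_0\ge\delta_1>\dots>\delta_{k_n}\ge n^{-1/20},\qquad\delta_{k+1}\le\delta_k/Q,\qquad c\log n\le k_n\le C\log n .$$
Let $m_k=m(\delta_k)$ and $M_k=m_1+\dots+m_k$. By \eqref{e:cube}, $m_k\le Cn^{1/5}$.

\emph{Step 2: the statistic.} Fix $y$ and $j\le n/2$. Slab $k$ consists of the rows in $(j+M_{k-1},j+M_k]$. For a path $\gamma$ across this slab, let $o(\gamma)$ be its starting position minus $y+vM_{k-1}$. Define
$$Y_k=\sup_\gamma\Big(\delta_k\overline W(\gamma)+\epsilon_0\delta_k^2|\overline X(\gamma)|-L\delta_k^2|o(\gamma)|\Big),\qquad\Xi(y,j)=\sum_{k=1}^{k_n}Y_k .$$
The $Y_k$ are independent and $\cG_j$-measurable. Suppose that a path starts at $(y,j+1)$ and crosses all the slabs, with pieces $\gamma^k$. Then $|o(\gamma^k)|\le\sum_{i<k}|\overline X(\gamma^i)|$. Choose $Q$ so that $L\sum_{k>i}\delta_k^2\le\epsilon_0\delta_i^2$ for all $i$. The rewards for $|\overline X|$ then outweigh the penalties for $|o|$, and
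\begin{equation}\label{e:xi}
\Xi(y,j)\ge\sum_k\delta_k\overline W(\gamma^k).
\end{equation}

\emph{Step 3: a typical point.} Drop the index $k$, and let $y_0$ be an integer nearest to $y+vM_{k-1}$. With passage times taken across slab $k$, put
$$\zeta^\pm=\sup_x\big(\overline F_m^{\pm\epsilon_0\delta}(x)-\overline F_m^{\pm\epsilon_0\delta}(y_0)-L\delta|x-y_0|\big)\ge0 .$$
Since $\overline F_m^u$ is convex in $u$,
$$Y\le Y':=(1-\epsilon_0)\delta\overline F_m^0(y_0)+\epsilon_0\delta\max_\pm\overline F_m^{\pm\delta}(y_0)+\delta(\zeta^++\zeta^-)+L\delta^2 .$$
Lemmas \ref{l:scale} and \ref{l:gap}, and Corollary \ref{c:upper}(ii) with $\beta=L\delta\le1$, give
$$\E Y'\le-(1-\epsilon_0)c_*+C\epsilon_0+C/L+L\delta^2\le-c_*/2$$
for a suitable choice of $\epsilon_0$, $L$ and $\delta_0$. The same results give $\E(Y')^2\le C$ and $\E e^{cY'}\le C$. By Taylor's theorem there is a constant $\theta>0$ with $\E e^{\theta Y_k}\le e^{-\theta c_*/4}$ for all $k$. Put $b_n=c_*k_n/8$. Then
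\begin{equation}\label{e:ximgf}
\E e^{\theta\Xi(y,j)}\le e^{-2\theta b_n}.
\end{equation}
Define $\cE(y,j)=\{\Xi(y,j)\ge-b_n\}$ for $j\le n/2$, and let $\cE(y,j)$ be empty for larger $j$. This test has density at most $e^{-\theta b_n}\le n^{-\alpha}$.

\emph{Step 4: a point of the geodesic.} Write $\Gamma(a,b]$ for the part of $\Gamma$ in the rows $a+1,\dots,b$. We claim that
\begin{equation}\label{e:palm}
\E\overline W(\Gamma(a,b])\ge-C\sqrt n\qquad(0\le a<b\le n).
\end{equation}
The whole geodesic has mean $-d_n(h)\ge-C\sqrt n$, and $\E\overline W(\Gamma(0,a])\le\E\overline F_a^0\le0$. With passage times taken across the rows $b+1,\dots,n$,
$$\overline W(\Gamma(b,n])\le\sup_x\big(\overline F_{n-b}^0(x)-n^{-1/2}|x|\big)+n^{-1/2}X_n .$$
The right side has mean at most $C\sqrt n$, by Corollary \ref{c:upper}(ii) and Lemma \ref{l:basic}(iii). This proves \eqref{e:palm}.

Let $\tau$ be uniform on $\{1,\dots,\lfloor n/2\rfloor\}$ and independent of the weights, and put $\Xi^*=\Xi(\Gamma_\tau,\tau)$. As $j$ runs through a residue class modulo $m_k$, the slabs with index $k$ tile an interval of rows. So \eqref{e:xi} and \eqref{e:palm} give, for large $n$,
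$$\E\Xi^*\ge-Cn^{-1/2}\sum_k\delta_km_k\ge-1 .$$
By \eqref{e:ximgf}, $\P(\Xi^*\ge r)\le\P(X_n>x)+(x+1)e^{-\theta r}$ for every $x\ge 0$. Taking $x=ne^{\theta r/2}$ bounds this by $Cne^{-\theta r/2}$ for $r\ge0$, so $\E(\Xi^*)_+^2\le C\log^2n$. By Cauchy--Schwarz,
$$b_n-1\le\E(\Xi^*+b_n)_+\le C\log n\;\P(\Xi^*\ge-b_n)^{1/2}.$$
Since $b_n\ge c\log n$, the success rate is bounded below.
\end{proof}

This completes the proof of Theorem \ref{t:super}.

\begin{proof}[Proof of Theorem \ref{t:shape}]
We may assume that $\alpha<1/3$ in Theorem \ref{t:super}. By Lemma \ref{l:scale}, the inequality $n\Delta_h(3\delta)\le1/\delta$ fails when $n$ is a large multiple of $\delta^{-4/(1+\alpha)}$. Hence, locally uniformly in $h$,
\begin{equation}\label{e:power}
\Delta_h(\delta)\ge c\delta^p,\qquad p=\frac4{1+\alpha}-1\in(2,3).
\end{equation}
If $v_1$ and $v_2$ are dual to $h-\delta$ and $h+\delta$, then $\Delta_h(\delta)\le\delta(v_1-v_2)$ by convexity. So $\delta\le C|v_1-v_2|^{1/(p-1)}$. This shows that supergradients of $g$ are unique and that $g'$ is H\"older continuous with exponent $1/(p-1)>1/2$.

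Next, $\cA(t)=\int\psi_+$, where $\psi(u)=-ut-G_0(u)$ is concave, $\psi(0)=0$ and $\psi(u)\le|ut|$. If $\psi(2u)\ge0$ for a small $u$, then
$$c|u|^p\le\Delta_{h+u}(|u|)=2\psi(u)-\psi(2u)\le2|ut| .$$
So for small $t$ the set $\{\psi>0\}$ lies within distance $C|t|^{1/(p-1)}$ of $0$. Thus $\cA(t)\le C|t|^{1+2/(p-1)}$, and this exponent is larger than $2$.
\end{proof}

\section{Deviations of the endpoint and the midpoint}\label{s:dev}
Fix dual $v$ and $h$. By \eqref{e:power}, $G$ is strictly convex on $(\mu,1)$. So the set on which
$$\psi_{t,\epsilon}(u)=\epsilon+G(h)+(h-u)(v+t)-G(u)$$
is positive shrinks to $h$ as $t,\epsilon\to0$. We take $t$ and $\epsilon$ small throughout. The two halves of Theorem \ref{t:dev} are proved separately.

\subsection{Upper bound}
Let $\cV(t)$ be the event that $W_n^h(y)\ge n(G(h)-\epsilon)$ for some $y\ge(v+t)n-1$ if $t>0$, or for some $y\le(v+t)n+1$ if $t<0$. We claim that
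\begin{equation}\label{e:chernoff}
\P(\cV(t))\le C\exp\Big(-\frac{n\cA(t)}{4\kappa}+\lambda_0\epsilon n\Big).
\end{equation}
We may assume that $\cA(t)>0$. Let $h'$ be the midpoint of the interval $\{\psi_{t,0}>0\}$, and let $4\kappa\lambda$ be its length. Then $h-h'$ has the sign of $t$, so on $\cV(t)$,
$$F_n^{h'}\ge n\big(G(h)+(h-h')(v+t)-\epsilon\big)-1 .$$
Markov's inequality and the upper bound of Proposition \ref{p:mgf} give \eqref{e:chernoff}.

By Lemma \ref{l:ltail}, outside an event of superexponentially small probability we have $F_n^h\ge n(G(h)-\epsilon)$ and $W_{2n}^h(\lfloor2vn\rfloor)\ge2n(G(h)-\epsilon)$. The deviation of the endpoint then implies $\cV(t)$. For the midpoint, one of the two halves of the geodesic has $W^h\ge n(G(h)-\epsilon)$. So either $\cV(t)$ holds, or one of at most $2vn+1$ translates of $\cV(-t)$ does. Letting $\epsilon\to0$ proves both upper bounds in Theorem \ref{t:dev}.

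\subsection{Lower bound}
We first bound the cost of one heavy path.

\begin{lemma}\label{l:cost}
$\displaystyle\liminf_{n\to\infty}\frac1n\log\P\Big(W_n^h(\lfloor(v+t)n\rfloor)\ge n(G(h)+\epsilon)\Big)\ge-\frac1{4a}\int(\psi_{t,\epsilon})_+$.
\end{lemma}

\begin{proof}
For $w>0$ and $r<w$, let $J(w,r)=-\lim_n n^{-1}\log\P(T_n(\lfloor wn\rfloor)\ge rn)$. By superadditivity this limit exists and is finite and convex, it vanishes for $r<g(w)$, and $\P(T_n(z)\ge s)\le e^{-nJ(z/n,s/n)}$. Put $w_0=v+t$ and $r_0=G(h)+hw_0+\epsilon$. Then $r_0<w_0$, because $g(v)<v$. We must bound $J_0=J(w_0,r_0)$, and may assume that $J_0>0$.

A supporting plane of $J$ at $(w_0,r_0)$ has positive slope $\lambda$ in $r$. Write it as
$$J(w,r)\ge\lambda(r-h'w-\beta),\qquad\text{with equality at }(w_0,r_0).$$
Letting $r\uparrow g(w)$ gives $\beta\ge G(h')\ge0$. So $\psi_{t,\epsilon}(h')\ge J_0/\lambda>0$, and $h'$ is close to $h$. Moreover $\P(W_n^{h'}(z)\ge s)\le e^{\lambda(n\beta-s)}$ for $s>0$, and $W_n^{h'}(z)\le z$. Therefore $\E e^{\lambda W_n^{h'}(z)}\le1+\lambda ze^{\lambda n\beta}$.

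Let $\lambda'=\min(\lambda,\lambda_0)$. Jensen's inequality and Lemma \ref{l:basic}(ii) give $\Lambda(\lambda',h')\le\lambda'\beta$. By the lower bound of Proposition \ref{p:mgf},
$$0<\frac{\lambda'}{\lambda}J_0=\lambda'(r_0-h'w_0-\beta)\le\frac1{4a}\int_{h'-2a\lambda'}^{h'+2a\lambda'}\psi_{t,\epsilon}(u)\,du .$$
If $\lambda'=\lambda_0$, the integral is negative for small $t$ and $\epsilon$, by strict convexity of $G$. Hence $\lambda'=\lambda$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{t:dev}]
Take $t'$ with the sign of $t$ and $|t'|>|t|$, and a large integer $k$. Divide the $n$ rows into $k$ nearly equal blocks. Prescribe positions at the block boundaries which follow the line of velocity $v+t'$ from the origin. Let $\gamma$ be the concatenation of the geodesics between them, and let $\cV$ be the event that each piece has $W^h$ at least $G(h)+\epsilon$ per row. By independence and Lemma \ref{l:cost},
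$$\P(\cV)\ge\exp\Big(-\frac n{4a}\int(\psi_{t',\epsilon})_+-o(n)\Big).$$

Fix $h_1\in(\mu,h)$. Apply Lemma \ref{l:basic}(i) with $\lambda=n^{-1/2}$ and take a union bound. With probability tending to one, every path starting in $[0,Cn]\times[1,2n]$ and meeting $m\le2n$ rows satisfies
\begin{equation}\label{e:typical}
W^h\le mG(h)+n^{2/3},\qquad W^{h_1}\le mG(h_1)+n^{2/3}.
\end{equation}
Given $\gamma$ and its weights, the other weights are conditioned on a decreasing event. By the Harris inequality, with conditional probability tending to one given $\cV$, the bounds \eqref{e:typical} hold for all such paths that are edge-disjoint from $\gamma$.

Suppose that this is so, and that the part of $\Gamma$ after its last common vertex with $\gamma$ meets $m$ rows. The corresponding part of $\gamma$ has $W^h\ge m(G(h)+\epsilon)-Cn/k$, and $\Gamma$ does at least as well. So \eqref{e:typical} gives $m\le Cn/(k\epsilon)$. This last part of $\Gamma$ also has $W^h\ge0$, so by the second bound in \eqref{e:typical} its displacement is at most $C(m+n^{2/3})$. Hence $|X_n^h-(v+t')n|\le Cn/(k\epsilon)$, which implies the required deviation when $k$ is large. Letting $t'\to t$ and $\epsilon\to0$ gives $p_n^{\rm end}(t)\ge\exp(-n\cA(t)/(4a)-o(n))$.

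For the midpoint, continue $\gamma$ through $n$ more rows with velocity $v-t'$, ending at $\lfloor2vn\rfloor$. This costs a second factor, with $-t'$ in place of $t'$; a bounded adjustment of the last endpoint changes the weight by a bounded amount. If the point-to-point geodesic misses the vertex $(\gamma_n,n)$, consider its excursion away from $\gamma$ around that vertex. By the same comparison this excursion meets at most $Cn/(k\epsilon)$ rows. So $|X_n^{\rm mid}-(v+t')n|\le Cn/(k\epsilon)$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cubic}]
The function $G_0(-u)$ is the Legendre transform of the convex function $s\mapsto g(v)+hs-g(v+s)$. For small $u$, the inequality with $c_2$ gives $G_0(u)\ge u^2/(4c_2)$, and the one with $c_1$ gives $G_0(u)\le u^2/(4c_1)$. Since $\cA(t)=\int(-ut-G_0(u))_+\,du$, these imply $\cA(t)\le C|t|^3$ and $\cA(t)\ge c|t|^3$ respectively. Now apply Theorem \ref{t:dev}. The last assertion holds because a concave function is twice differentiable almost everywhere.
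\end{proof}

\end{document}
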